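\documentclass[english]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sJ}{\mathcal{J}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\Av}{Av}

\title{Compact K\"ahler manifolds \\ admitting ramified endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

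\begin{document}

\begin{abstract}
A compact K\"ahler manifold with a surjective endomorphism is a locally trivial bundle, with fibre of Fano type, over a manifold on which the induced map is \'etale. If the fibre is toric, the bundle splits on a finite \'etale cover. This is always the case in algebraic dimension zero, and for non-algebraic manifolds of dimension at most four.
\end{abstract}

\subjclass[2020]{32J27, 32H50, 14E30, 14M25}
\keywords{endomorphism, compact K\"ahler manifold, Fano type, toric bundle}

\maketitle
\tableofcontents

\section{Introduction}

By an endomorphism we mean a surjective holomorphic map $f:X\to X$. H\"oring and Peternell \cite{HP11} classified the non-algebraic compact K\"ahler threefolds with an endomorphism of degree at least two. When $f$ is ramified, each entry of their list is, up to \'etale cover, a $\PP^1$-bundle over a surface on which $f$ induces an \'etale map. In all but one case they show that the bundle splits. In this paper we prove that a bundle structure of this kind exists for every compact K\"ahler manifold, algebraic or not.

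A normal projective variety $F$ is of \emph{Fano type} if there is a klt pair $(F,\Delta)$ with $-(K_F+\Delta)$ ample. An endomorphism of $F$ is \emph{int-amplified} if all its eigenvalues on $N^1(F)$ have modulus greater than one \cite{Men20}.

\begin{theorem}\label{thmA}
Let $X$ be a compact K\"ahler manifold, and let $f:X\to X$ be an endomorphism. Then there exist a locally trivial holomorphic fibre bundle $\pi:X\to Y$ over a compact K\"ahler manifold and an \'etale endomorphism $g$ of $Y$ such that
\begin{enumerate}
\item $\pi\circ f=g\circ\pi$;
\item the fibre $F$ is a projective manifold of Fano type;
\item each map $X_y\to X_{g(y)}$ is, under suitable identifications of the two fibres with $F$, an int-amplified endomorphism of $F$.
\end{enumerate}
\end{theorem}

Since $F$ is simply connected, it is a point exactly when $f$ is \'etale.

It is conjectured that a rationally connected manifold with an int-amplified endomorphism is toric (cf.\ \cite[Question 4.4]{Fak03}). For toric fibres we determine the bundle. Let $F$ be a projective toric manifold with torus $T=(\C^*)^r$, and let $L_1,\dots,L_r$ be line bundles on $Y$. They define a principal $T$-bundle, and we denote the associated $F$-bundle by $F(L_1,\dots,L_r)$. For $F=\PP^r$ this is the projectivisation of $\sO_Y\oplus L_1\oplus\dots\oplus L_r$.

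\begin{theorem}\label{thmB}
In the situation of Theorem \ref{thmA}, suppose that $F$ is toric of dimension $r\geq1$. Then, up to \'etale cover and iteration,
\begin{equation}\label{split}
X\simeq F(L_1,\dots,L_r),\qquad g^*L_i\simeq L_i^{\otimes q_i},
\end{equation}
where the $q_i\geq2$ are integers such that $(t_i)\mapsto(t_i^{q_i})$ extends to an endomorphism of $F$. If $g$ is an automorphism, we can take $X\simeq Y\times F$.
\end{theorem}

Conversely, a manifold as in \eqref{split} has a ramified endomorphism: compose the power map $F(L_i)\to F(L_i^{\otimes q_i})\simeq g^*X$ with the projection $g^*X\to X$. In two non-algebraic situations the hypothesis on $F$ is automatic.

\begin{corollary}\label{corC}
Let $X$ be a non-algebraic compact K\"ahler manifold. Suppose that the algebraic dimension $a(X)$ is zero, or that $\dim X\leq4$. Then some finite \'etale cover of $X$ admits a ramified endomorphism if and only if some finite \'etale cover of $X$ is of the form described in Theorem \ref{thmB}.
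\end{corollary}

For threefolds we obtain $X\simeq\PP(\sO_Y\oplus L)$ with $g^*L\simeq L^{\otimes q}$. This includes the case of \cite[Thm.1.3]{HP11} in which the vector bundle was not determined.

The closest earlier results in higher dimension assume that $f$ is int-amplified on all of $X$. Under this hypothesis Meng \cite{Men20} and Yoshikawa \cite{Yos21} in the projective case, and Matsumura and Zhong \cite{MaZ26} in the K\"ahler case, obtain on a cover a fibration over a torus whose periodic fibres are of Fano type. Meng and Zhang \cite{MZa23} treat arbitrary endomorphisms of projective threefolds. The splitting problem for projective bundles goes back to Amerik \cite{Ame03}; see \cite{AK17,NZo23} for results over special bases.

Two questions are left open. We do not prove that $F$ is always toric. We also do not classify the \'etale map $g$; for this see \cite{Fuj02,NZ09,HP11,Fuj25}.

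{\em Guide to the reader.}
Section \ref{secbasic} contains preliminaries. In Section \ref{secfibration} we construct $\pi$ as the quotient by the rational curves whose iterated preimages have small volume, and show that it is smooth and that $g$ is \'etale. Section \ref{secfibres} is the main step: we prove that the fibres are of Fano type and that $f$ is int-amplified along them. Local triviality follows in Section \ref{sectrivial}. Theorem \ref{thmB} and Corollary \ref{corC} are proved in Section \ref{sectoric}.

\section{Notation and basic results}\label{secbasic}

Manifolds are connected. Throughout, $(X,\omega)$ is a compact K\"ahler manifold of dimension $n$, and $f$ is an endomorphism of degree $d$. A klt pair has an effective boundary; when negative coefficients are allowed we say sub-klt. Convex combinations of sub-klt pairs are sub-klt.

\subsection{Endomorphisms}

The map $f$ is finite and flat, and on real cohomology $f^*$ is bijective with inverse $f_*/d$. Let $R$ be the ramification divisor. Then $f^k$ has ramification divisor $R_k=\sum_{j=0}^{k-1}f^{j*}R$.

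``Up to \'etale cover and iteration'' means that $(X,f)$ is replaced by a finite \'etale cover together with a lift of an iterate of $f$. Every finite \'etale cover is dominated by one to which $f$ lifts. Indeed, in a finitely generated group, the intersection of all subgroups of index at most $m$ is mapped into itself by every endomorphism.

\begin{lemma}\label{lemklt}
Let $u:Z'\to Z$ be a finite surjective map of degree $e$ between complex manifolds, with ramification divisor $R_u$. If $(Z',\Gamma)$ is klt, then so is $(Z,\frac1e u_*(R_u+\Gamma))$.
\end{lemma}

\begin{proof}
We work locally on $Z$. Let $J$ be the Jacobian of $u$ and $\gamma$ a multivalued equation of $\Gamma$. Then
\[
\prod_{x\in u^{-1}(z)}|J\gamma(x)|^{-2/e}\leq\frac1e\sum_{x\in u^{-1}(z)}|J\gamma(x)|^{-2},
\]
and the integral of the right hand side is $\frac1e\int|\gamma|^{-2}<\infty$.
\end{proof}

\subsection{Vertical ramification}

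Let $\psi:X\dashrightarrow W$ be a dominant meromorphic map with irreducible general fibre, and set $m=\dim W$. The pull-backs of top forms on $W$ span a saturated invertible subsheaf $\sL_\psi\subset\Omega^m_X$. A prime divisor is \emph{$\psi$-vertical} if it does not dominate $W$. We denote by $R^\psi$ and $R_k^\psi$ the $\psi$-vertical parts of $R$ and $R_k$.

We say that $f$ \emph{preserves} $\psi$ if it induces a meromorphic self-map of $W$. In this case a prime divisor is vertical if and only if its image is, so $R_k^\psi=\sum_{j<k}f^{j*}R^\psi$.

\begin{lemma}\label{lemvertical}
If $f$ preserves $\psi$, the pull-back of forms gives a map $f^*\sL_\psi\to\sL_\psi$ whose zero divisor is $R^\psi$.
\end{lemma}

\begin{proof}
Let $D$ be a prime divisor. If $D$ is not vertical, then $\psi$ is a submersion at general points of $D$ and of $f(D)$, and these lie over general points of $W$. So the map does not vanish along $D$.

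If $D$ is vertical, then $f(D)$ is invariant by the foliation defined by $\psi$. Near a general point of $f(D)$ there are coordinates $y_i$ such that $f(D)=\{y_1=0\}$ and $dy_1\wedge\dots\wedge dy_m$ generates $\sL_\psi$. In suitable coordinates near $D$, the map $f$ is $(x_1^a,x_2,\dots,x_n)$. Hence the order of vanishing is $a-1$.
\end{proof}

The rationally connected quotient of $X$ is almost holomorphic and preserved by $f$, and its base is not uniruled \cite{Cam04,GHS03}. We use Ou's theorem \cite{Ou25} that a non-uniruled compact K\"ahler manifold has pseudoeffective canonical bundle. The following argument is that of \cite[Thm.4.1]{AKP08}.

\begin{lemma}\label{lemmrc}
If $\psi$ is the rationally connected quotient, then $R^\psi=0$.
\end{lemma}

\begin{proof}
By Ou's theorem $\sL_\psi$ is pseudoeffective. Thus $R_k^\psi\cdot\omega^{n-1}\leq\sL_\psi\cdot\omega^{n-1}$ for all $k$. The volumes of hypersurfaces have a positive lower bound, so $R^\psi=0$.
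\end{proof}

\subsection{Invariant ideals}

\begin{lemma}\label{lemideal}
Let $0\neq I\subsetneq\sO_X$ be a coherent ideal such that $I\subset f^*I$. Then its zero set contains a compact submanifold $S$ such that $f^{m*}I_S=I_S$ for some $m\geq1$.
\end{lemma}

\begin{proof}
The increasing sequence $f^{k*}I$ is stationary, so $f^*I=I$ by faithful flatness. Choose $J\supset I$ maximal among the proper coherent ideals fixed by some iterate, and replace $f$ by this iterate.

Let $S_i$ be the irreducible components of $V(J)$, with multiplicities $m_i$. By flatness the sets $f^{-1}(S_i)$ are unions of components, and no two share a component. Hence there is a permutation $\sigma$ with $f^*[S_i]=e_i[S_{\sigma(i)}]$ and $m_{\sigma(i)}=e_im_i$. This forces $e_i=1$ for all $i$. The ideal $f^*I_{S_i}$ has no embedded components, again by flatness, so it equals $I_{S_{\sigma(i)}}$. By maximality $J$ is the ideal of an irreducible subvariety $S$, say of codimension $c$.

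Let $J'\supsetneq J$ be generated by $J$ and the $c\times c$ minors of the Jacobian matrix of local generators $h_i$ of $J$. The functions $h_i\circ f$ also generate $J$, so the chain rule gives $J'\subset f^*J'$. As above $f^*J'=J'$. Therefore $J'=\sO_X$, that is, $S$ is smooth.
\end{proof}

\section{Construction of the fibration}\label{secfibration}

The aim of this section is to construct a submersion $\pi:X\to Y$ with rationally connected fibres such that $f$ induces an \'etale map on $Y$.

\subsection{Small rational curves}\label{subsmall}

Set $\omega_k=(f^*)^{-k}[\omega]$. For an irreducible curve $C$ we have
\[
\omega_k\cdot C=d^{-k}\,\omega\cdot f^{k*}C>0,
\]
where $f^{k*}C$ is the flat pull-back. It follows that there is a constant $c_0\geq1$, independent of $k$ and $C$, such that
\begin{equation}\label{compare}
c_0^{-1}\,\omega_k\cdot C\leq\omega_{k+1}\cdot C\leq c_0\,\omega_k\cdot C,\qquad \omega_{k+1}\cdot f(C)\leq\omega_k\cdot C.
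\end{equation}
We call $C$ \emph{$(k,\eps)$-small} if it is rational and $\omega_k\cdot C\leq\eps$. For fixed $k$ and $\eps$ these curves lie in finitely many compact families of cycles, and all components of these cycles are again small.

Let $S\subset X$ be a compact submanifold. By \cite[Thm.1.1]{Cam04} there is an almost holomorphic fibration of $S$ whose very general fibres are the equivalence classes for the relation of being joined by a chain of $(k,\eps)$-small curves in $S$. Such a fibre $G$ is projective \cite{Cam81} and rationally connected \cite[IV.3.10]{Kol96}, and $N_1(G)$ is spanned by $(k,\eps)$-small curves \cite[IV.3.13.3]{Kol96}.

For $S=X$, denote this fibration by $\varphi_{k,\eps}$. Its relative dimension is non-decreasing in $\eps$, and also in $k$ by \eqref{compare}. So there are $r\geq0$ and $\eps_1>0$ such that, for each $\eps\leq\eps_1$, the relative dimension equals $r$ for all large $k$. The fibres of $\varphi_{k,\eps_1/c_0}$ are contained in those of $\varphi_{k,\eps_1}$ and of $\varphi_{k+1,\eps_1}$. Hence there is a single fibration $\varphi$ such that
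\[
\varphi_{k,\eps}=\varphi\qquad\text{for all }\eps\leq\eps_1\text{ and }k\geq k(\eps).
\]
By \eqref{compare} it is preserved by $f$.

\subsection{The ramification is horizontal}

\begin{proposition}\label{prophorizontal}
We have $R^\varphi=0$.
\end{proposition}

\begin{proof}
Suppose that $R^\varphi\neq0$. Fix $m\geq2n/\eps_1$ such that $K_X+m\omega$ is a K\"ahler class. Let $G$ be a very general fibre of the rationally connected quotient, and let $k\geq k(\eps_1)$. A component $G_k$ of $f^{-k}(G)$ is another general fibre. Let $u:G_k\to G$ be the restriction of $f^k$, and let $e$ be its degree. Set
\[
B=\tfrac1e\,u_*\big((R_k-R_k^\varphi)|_{G_k}\big),\qquad A=m\omega_k|_G,\qquad D=K_G+B+A.
\]
The pair $(G,B)$ is klt by Lemma \ref{lemklt}. Since $H^2(G,\R)=N^1(G)$, the class $A$ is ample; we represent it by a general $\R$-divisor such that $(G,B+A)$ is klt. The manifolds $G$ and $G_k$ have the same Picard number, so $u^*u_*=e$ on $N^1(G_k)$, and
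\[
u^*D\equiv(K_X+m\omega-R_k^\varphi)|_{G_k}.
\]
In particular $D$ is ample on a general $\varphi$-fibre $Z\subset G$. By Lemma \ref{lemmrc} each divisor $f^{j*}R^\varphi$ meets $G_k$. So the volume of $R_k^\varphi|_{G_k}$ tends to infinity, while the class of $G_k$ is fixed. We can therefore fix $k$ such that $D$ is not pseudoeffective.

By \cite[Cor.1.3.3]{BCHM10} some $D$-MMP $G=G^0\dashrightarrow\dots\dashrightarrow G^l$ ends with a contraction of fibre type. Let $i$ be the first index such that the locus of the extremal ray on $G^i$ meets the general $Z$. The map $G\dashrightarrow G^i$ is an isomorphism near the general $Z$.

We claim that this locus is covered by rational curves $C$ in the ray with $A^i\cdot C\leq2n$. By \cite[Thm.1]{Kaw91}, the locus of a negative extremal ray of a klt pair $(G^i,\Delta)$ is covered by rational curves in the ray with $-(K+\Delta)\cdot C\leq2n$. This settles the case where $A^i$ is non-positive on the ray. Otherwise we apply it with $\Delta=B^i$ and use $A^i\cdot C<-(K+B^i)\cdot C$.

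One of these curves $C$ meets a very general $Z$. By the negativity lemma its strict transform $\tilde C\subset G$ satisfies $A\cdot\tilde C\leq A^i\cdot C\leq2n$. So $\tilde C$ is $(k,\eps_1)$-small, and hence contained in $Z$. But then $D^i\cdot C=D\cdot\tilde C>0$, a contradiction.
\end{proof}

\subsection{Smoothness}

\begin{lemma}\label{lemsmall}
Let $S\subsetneq X$ be a compact submanifold with $f^{m*}I_S=I_S$, and let $E$ be a vector bundle on $S$ with $f^{m*}E\simeq E$. Then there is an $\eps>0$ with the following property. For all $k$, a $(k,\eps)$-small curve that meets $S$ is contained in $S$, and $E$ is trivial on its normalisation.
\end{lemma}

\begin{proof}
By \eqref{compare} we may assume that $m$ divides $k$. For a curve $C\not\subset S$, let $i(C)$ be the degree of the divisor defined by $I_S$ on the normalisation of $C$. A K\"ahler class on the blow-up of $S$ gives a bound $i(C)\leq c\,\omega\cdot C$, with $c$ independent of $C$. We apply it to the components of $f^{k*}C$. Since $f^{k*}I_S=I_S$, we obtain $i(C)\leq c\,\omega_k\cdot C$. If $C$ is small and $c\eps<1$, then $i(C)=0$.

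Similarly there is a constant $c'$ such that, on the normalisation of any curve $C\subset S$, all invertible quotients of $E$ and of $E^*$ have degree at least $-c'\omega\cdot C$. Pulling back by $f^k$ improves this bound to $-c'\omega_k\cdot C$. If $C$ is small and $c'\eps<1$, both bundles are nef on $C$, so $E$ is trivial.
\end{proof}

\begin{proposition}\label{propsmooth}
The fibration $\varphi$ is represented by a submersion $\pi:X\to Y$ onto a compact K\"ahler manifold, and $f$ induces an \'etale endomorphism $g$ of $Y$.
\end{proposition}

\begin{proof}
Write $\sL=\sL_\varphi$, and let $I$ be the ideal of zeros of $\sL\to\Omega_X^{n-r}$. By Proposition \ref{prophorizontal} the pull-back of a local generator of $\sL$ is a local generator. Its coefficients lie in $f^*I$, so $I\subset f^*I$.

Suppose that $I\neq\sO_X$, and let $S\subset V(I)$ be given by Lemma \ref{lemideal}. Choose $\eps\leq\eps_1$ as in Lemma \ref{lemsmall} for $E=N_{S/X}\oplus\sL|_S$, and choose $k\geq k(\eps)$. The pairs of points joined by a chain of $(k,\eps)$-small curves of a given length form a compact analytic subset of $X\times X$. For some length it contains the closure of the set of pairs lying in a general $\varphi$-fibre. By semicontinuity of fibre dimension, every point of $X$ is joined by such chains to a set of dimension at least $r$. Chains starting in $S$ stay in $S$. So a very general fibre $G$ of the quotient of $S$ by small curves has dimension at least $r$.

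The very free rational curves constructed in the proof of \cite[IV.3.10]{Kol96} arise from connecting chains by repeatedly deforming curves and smoothing trees. Triviality of a vector bundle is preserved by these operations. Hence there is a very free curve $v:\PP^1\to G$ such that $v^*E$ is trivial. Since $N_{G/S}$ is trivial too, $v$ is free in $X$, with
\[
h^0(v^*\Omega_X)=n-\dim G\leq n-r,\qquad\deg v^*\sL=0.
\]
Let $(v_t)_{t\in\Sigma}$ be the germ of deformations of $v$ in $X$. The evaluation map $\mathrm{ev}:\Sigma\times\PP^1\to X$ is a submersion. Each $v_t^*\Omega_X$ is a sum of line bundles of non-positive degree. For general $t$ the map $\sO\simeq v_t^*\sL\to v_t^*\Omega_X^{n-r}$ is non-zero, so at least $n-r$ summands are trivial. By semicontinuity $h^0(v_t^*\Omega_X)=n-r$ for all $t$. These sections span a subbundle of $\mathrm{ev}^*\Omega_X$, whose determinant agrees generically with $\mathrm{ev}^*\sL$. Both are saturated, so they agree everywhere. Thus $v(\PP^1)$ is disjoint from $V(I)$, a contradiction.

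So $\sL$ is a subbundle, and the foliation defined by $\varphi$ is regular. On a compact K\"ahler manifold, a regular foliation with a compact rationally connected leaf is defined by a submersion $\pi:X\to Y$ \cite[Cor.2.11]{Hor07}. The form $\pi_*\omega^{r+1}$ is K\"ahler. Finally $f$ maps leaves to leaves, and the induced map $g$ is \'etale since $\sL=\pi^*K_Y$.
\end{proof}

\section{The fibres}\label{secfibres}

\subsection{Reduction to an algebraic statement}\label{subreduction}

The fibres $X_y$ are rationally connected, so $\Pic X_y=H^2(X_y,\Z)$, and this group is torsion-free. The monodromy fixes the class of $\omega$, so it is finite by the Hodge index theorem. The remaining assertions of Theorem \ref{thmA} can be checked after an \'etale cover of $Y$. We therefore assume from now on that all the groups $\Pic X_y$ are identified with one lattice $\Lambda$. Then $f^*$ acts on $\Lambda$.

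\begin{lemma}\label{lemunit}
We have $\bigcap_kf^{k*}\Lambda=0$.
\end{lemma}

\begin{proof}
Suppose that $L=f^{k*}L_k$ with $L_k\in\Lambda$, for all $k$. There is a $c$ such that $|L\cdot C|\leq c\,\omega\cdot C$ for all curves in fibres. Hence $|L_k\cdot C|\leq c\,\omega_k\cdot C$. Take $\eps\leq\eps_1$ with $c\eps<1$, and $k\geq k(\eps)$. Then $L_k$ has degree zero on the $(k,\eps)$-small curves. These span $N_1$ of a very general fibre, so $L_k=0$.
\end{proof}

The map $g$ need not have periodic points. We use conjugate fibres instead. Choose a basis of $\Lambda_\Q$ which is very ample on the general fibre. The corresponding embeddings of general fibres in a product of projective spaces are parametrised by a connected complex manifold, which maps holomorphically to a Hilbert scheme. The Zariski closure over $\overline\Q$ of the image is irreducible, and very general points map to generic points of it. Thus for very general $y$ the fibres $X_y$ and $X_{g(y)}$ are conjugate under an automorphism of $\C$, compatibly with $\Lambda$. Composing with $f$, we obtain a self-map $u$ of $X_y$ that acts on $\Lambda$ as $f^*$ does, and to which the following statement applies.

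\begin{proposition}\label{propfibre}
Let $F$ be a rationally connected projective manifold. Let $u:F\to F$ be a finite surjective morphism of schemes, lying over an automorphism of $\C$, such that $\bigcap_ku^{k*}\Pic F=0$. Then
\begin{enumerate}
\item all eigenvalues of $u^*$ on $\Pic F$ have modulus greater than one;
\item $F$ is of Fano type.
\end{enumerate}
\end{proposition}

The proof takes up the rest of this section, in which $d$, $R$ and $R_k$ refer to $u$. We may iterate $u$ freely. Since $u$ is a morphism onto a conjugate of $F$, Lemma \ref{lemvertical} applies to it, and $u^*u_*=u_*u^*=d$ on $\Pic F$. In particular:
\begin{equation}\label{proportional}
\text{for a prime divisor $D$, every component of $u^{k*}D$ has class in $\Q_{>0}\,u^{k*}D$.}
\end{equation}
The hypothesis implies that no eigenvalue of $u^*$ is a root of unity.

A prime divisor $E$ is \emph{rigid} if $h^0(mE)=1$ for all $m\geq1$. For negative curves on surfaces, the next lemma goes back to Nakayama \cite{Nak02}.

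\begin{lemma}\label{lemrigid}
If $E$ is rigid, then after iteration $u^*E=aE$ with $a\geq2$.
\end{lemma}

\begin{proof}
Set $E_j=u^j(E)$. By \eqref{proportional} and induction, $E_j$ is rigid and $u^*E_{j+1}=a_jE_j$. If the $E_j$ were distinct, then $a_j=1$ for all $j\geq j_0$, and $E_{j_0}$ would lie in $\bigcap_ku^{k*}\Pic F$. So $E_i=E_j$ for some $i<j$, and pulling back gives $u^{(j-i)*}E=aE$. Since $1$ is not an eigenvalue, $a\geq2$.
\end{proof}

\subsection{A tower of Mori fibre spaces}

We consider rational maps $\psi:F\dashrightarrow W$, called \emph{stages}, together with boundaries $\Delta_W$. The first stage is $F$ itself, with $\Delta_F=0$. Each further stage is obtained by a divisorial contraction, a flip or a Mori fibre contraction for $K_W+\Delta_W$. For int-amplified maps, towers with such boundaries were used by Yoshikawa \cite{Yos21}. Here we do not know beforehand that the tower is compatible with $u$.

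Each $W$ is $\Q$-factorial and rationally connected. For a Mori fibre contraction, the vertical prime divisors are exactly the preimages of the prime divisors of the base. So, by taking strict transforms and preimages, each prime divisor $P\subset W$ determines a prime divisor $\tilde P\subset F$. The valuation $\ord_{\tilde P}$ restricts to $m_P\ord_P$ on $\C(W)$, and $m_P=1$ for almost all $P$. For a divisor $D$ on $F$ we set
\[
D_W=\sum_P\frac{\ord_{\tilde P}D}{m_P}\,P,\qquad\text{and we define}\qquad\Delta_W=\sum_P\Big(1-\frac1{m_P}\Big)P.
\]
If $P$ is contracted by a divisorial contraction, we call $\tilde P$ \emph{exceptional} for all later stages. The \emph{$W$-divisors} are the divisors $\tilde P$ for $P\subset W$ together with the exceptional divisors. Let $V_W\subset\Pic(F)_\Q$ be their span. We need four properties.

(a) The pair $(W,\Delta_W)$ is klt. This is clear for birational steps. For a Mori fibre contraction $W\to W'$, the canonical bundle formula \cite[Thm.4.1]{Amb05} gives a klt boundary on $W'$ which is at least the discriminant of $(W,\Delta_W)$. The discriminant is at least $\Delta_{W'}$.

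(b) An effective divisor with class in $V_W$ is a sum of $W$-divisors. A rational function lies in $\C(W)$ if and only if its zeros and poles are $W$-divisors. Both statements follow by induction, by restricting to the general fibre of each Mori fibre contraction.

(c) By (b), exceptional divisors are rigid, and $\psi$-vertical prime divisors are $W$-divisors. The map $D\mapsto D_W$ identifies $N^1(W)_\Q$ with the quotient of $V_W$ by the exceptional classes. Birational steps do not change $V_W$, and a Mori fibre contraction replaces it by a hyperplane.

(d) Let $\alpha\neq0$ be a rational differential form on $W$, and let $\dv_F\alpha$ be the divisor of $\psi^*\alpha$. Its components are $\psi$-vertical. At a general point of $\tilde P$ the map $\psi$ is $(t,z,w)\mapsto(t^{m_P},z)$, so
\[
(\dv_F\alpha)_W=\dv\alpha+\sum_P\eps_P\Big(1-\frac1{m_P}\Big)P.
\]
Here $\eps_P=1$ if $\alpha$, rescaled to have order zero along $P$, restricts to the zero form on $P$; otherwise $\eps_P=0$. For top forms we get $(\dv_F\alpha)_W=\dv\alpha+\Delta_W$.

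We call a stage \emph{stable} if $u^*V_W=V_W$ and each exceptional divisor satisfies $u^*E=a_ER$ with $R$ replaced by $E$, that is, $u^*E=a_EE$ for some integer $a_E$. By Lemma \ref{lemrigid} the second condition always holds after iteration, and $a_E\geq2$. By (b), a stable stage is preserved by $u$.

\begin{lemma}\label{lemnotpsef}
If $W$ is stable and not a point, then $K_W+\Delta_W$ is not pseudoeffective.
\end{lemma}

\begin{proof}
The action of $u^*$ on $N^1(W)$ given by (c) preserves the effective classes. By (d) and Lemma \ref{lemvertical},
\[
K_W+\Delta_W\equiv u^{k*}(K_W+\Delta_W)+\sum_{j<k}(u^{j*}R^\psi)_W.
\]
Suppose that $K_W+\Delta_W$ is pseudoeffective. Taking degrees and letting $k$ grow, we see that $R^\psi$ is exceptional. Let $E$ be the sum of the $\psi$-vertical exceptional divisors. Then $R^\psi=u^*E-E$, so $\sL_\psi(E)$ is fixed by $u^*$, hence trivial.

By (b), a trivialising section is the pull-back of a rational top form $\eta$ on $W$. By (d) we have $\dv\eta+\Delta_W=0$. Thus $\Delta_W=0$ and $K_W\sim0$. Being klt, $W$ then has canonical singularities, so $\eta$ is regular on a resolution. This is impossible since $W$ is rationally connected.
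\end{proof}

\begin{lemma}\label{lemstable}
Let $W$ be stable, and let $p:W\to W'$ be a Mori fibre contraction for $K_W+\Delta_W$. Then $W'$ is stable after iteration.
\end{lemma}

\begin{proof}
After iteration no quotient of two distinct eigenvalues of $u^*$ is a root of unity. For $j\geq0$ set $V^j=(u^*)^{-j}V_{W'}\subset V_W$. By the Skolem--Mahler--Lech theorem, a given class lies either in all the $V^j$ or in only finitely many of them.

By (b), the components of an effective divisor with class in $V^j$ have their classes in $V^j$. The quotients of two sections of a line bundle in $V^j$ form a field $\mathbb K_j\subset\C(W)$, and $\mathbb K_0=\C(W')$. Characteristic polynomials of sections show that $\mathbb K_j$ is an algebraic extension of $u^*\mathbb K_{j+1}$.

Let $\sN_j\subset\Omega_F$ be the saturated subsheaf spanned by the differentials of elements of $\mathbb K_j$, and let $\sM_j$ be the saturation of $\sum_{i\geq j}\sN_i$. Then $\sM_j$ contains $\sM_{j+1}$ and is the saturation of $u^*\sM_{j+1}$. Comparing ranks, we see that $\sM=\sM_j$ does not depend on $j$. Let $Z$ be the zero divisor of $u^*\det\sM\to\det\sM$.

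\smallskip
{\em Step 1. Each component $D$ of $Z$ lies in all the $V^j$.}
Otherwise $D\notin V^j$ for all $j\geq j_0$. Choose $j_1$ such that $\sN=\sum_{j=j_0}^{j_1}\sN_j$ has the same rank as $\sM$.

Let $i\geq0$, let $D'$ be a component of $u^{i*}D$, and let $j\geq j_0$. By \eqref{proportional} we have $D'\notin V^j$, so $\ord_{D'}$ is trivial on $\mathbb K_j$. Hence, for any $k$, a transcendence basis of $u^{k*}\mathbb K_{j+k}$ restricts to algebraically independent functions on $D'$. Their differentials are then linearly independent at a general point of $D'$, so they generate $\sN_j$ there. Thus at the generic point of $D'$ we have $\sN_j=u^{k*}\sN_{j+k}$, and so $\sN\subset u^{k*}\sM$.

The determinant of $u^{k*}\sM\to\sM$ vanishes along $\sum_{i<k}u^{i*}Z$. Therefore $\sum_{i<k}u^{i*}D$ is bounded, for all $k$, by the divisor of the torsion sheaf $\sM/\sN$. This is absurd.

\smallskip
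{\em Step 2. We have $\sM=\sN_0$.}
The subspace $\bigcap_jV^j$ is stable under $u^*$, and by Step 1 it contains $(1-u^*)\det\sM$. Since $1-u^*$ is invertible, $\det\sM\in V_{W'}$.

Suppose that $b=\operatorname{rk}\sM-\dim W'$ is positive. Choose a rational section $\alpha=dh_1\wedge\dots\wedge dh_b\wedge p^*\eta$ of $\det\sM$, with $h_i\in\C(W)$ and $\eta$ a top form on $W'$. Let $\Phi$ be a general fibre of $p$, and let $\beta$ be the restriction of $dh_1\wedge\dots\wedge dh_b$ to $\Phi$. By (d),
\[
\dv\beta+\Delta'\equiv0,\qquad\text{where }\ \Delta'=\sum_P\eps_P\Big(1-\frac1{m_P}\Big)P|_\Phi.
\]
Moreover $\beta$, rescaled to have order zero, restricts to zero on each component of $\Delta'$.

The pair $(\Phi,\Delta_W|_\Phi)$ is klt and log Fano. Hence $m(\dv\beta+\Delta')=\dv h$ for some $m\geq1$ and some rational function $h$. Let $\Phi'$ be the normalisation of $\Phi$ in $\C(\Phi)(h^{1/m})$. It has ramification index $m_P$ over the components of $\Delta'$ and is unramified over all other divisors. So $\Phi'$ is of Fano type, and $h^{-1/m}\beta$ is regular on its smooth locus. This form extends to a resolution \cite{GKKP11}, which is rationally connected \cite{Zha06}. This is a contradiction.

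\smallskip
The field $\C(W')$ is algebraically closed in $\C(F)$, so Step 2 shows that $u$ preserves $F\dashrightarrow W'$. The space $V_{W'}$ is spanned by exceptional and vertical divisors. Hence it is stable under $u^*$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propfibre}(1)]
By Lemma \ref{lemnotpsef} and \cite[Cor.1.3.3]{BCHM10}, we can run an MMP from any stable stage of positive dimension to a Mori fibre space. Its base is stable after iteration, by Lemma \ref{lemstable}. So after iteration we obtain a finite tower of stable stages which ends with a point.

The spaces $V_W$ form an invariant flag with one-dimensional quotients. Its last member is spanned by exceptional divisors, which are eigenvectors. Thus all eigenvalues of $u^*$ are rational, hence integers. They are different from $0$ and $\pm1$.
\end{proof}

\subsection{Fano type}

We keep this tower. A \emph{form} on $W$ will mean a formal root of a non-zero rational pluricanonical form, normalised so that $\dv s\sim_\Q K_W$. It is \emph{integrable} if $\int|s|^2<\infty$. Equivalently, the log discrepancy $\ld_s$ of the pair $(W,-\dv s)$ is positive on all divisorial valuations. Integrable forms exist, and they stay integrable under pull-back by generically finite rational maps.

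Let $\Av_k(s)$ be the geometric mean of $s$ over the inverse branches of the map induced by $u^k$ on $W$. Explicitly,
\[
\Av_k(s)=s\cdot\operatorname{Norm}_{u^k}(s/u^{k*}s)^{1/d^k}.
\]
As in Lemma \ref{lemklt}, it is integrable if $s$ is. Lemma \ref{lemvertical} gives $\dv_F\Av_k(s)=d^{-k}u^k_*(\dv_Fs-R^\psi_k)$. By part (1), the operators $d^{-k}u^k_*=(u^*)^{-k}$ tend to zero. Hence, for fixed $s$,
\begin{equation}\label{average}
-\dv\Av_k(s)=\Delta_W+B_k^W+o(1),\qquad B_k^W=(d^{-k}u^k_*R_k)_W.
\end{equation}
Here $o(1)$ denotes a difference of two effective $\Q$-divisors whose classes tend to zero.

\begin{proof}[Proof of Proposition \ref{propfibre}(2)]
We show, starting from the end of the tower, that each $\Delta_W$ is dominated by a boundary which is klt and log Fano. Let $p:W\dashrightarrow W'$ be one step, and assume the statement for $W'$. We first construct an effective $\Q$-divisor $H$, a rational number $\theta\in(0,1)$ and integrable forms $s_k$ such that
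\begin{equation}\label{goal}
-\dv s_k\geq\Delta_W+\theta H+o(1).
\end{equation}

{\em 1st case. $p$ is birational.}
Let $H$ be a small effective ample $\Q$-divisor on $W$. By assumption there is an integrable form $t$ with $-\dv t\geq\Delta_{W'}+p_*H$ on $W'$. If $p$ is a flip, take $s_k=t$.

Otherwise let $P$ be the contracted divisor. On $W$ we have $-\dv t\geq\Delta_W+H-cP$ for some $c$. Since $u^*\tilde P=a\tilde P$ with $a\geq2$, there is a $c'>0$ with $B_k^W\geq c'P$ for all $k\geq1$. Choose $\theta$ with $\theta c\leq(1-\theta)c'$, and set $s_k=t^\theta\Av_k(t)^{1-\theta}$.

{\em 2nd case. $p$ is of fibre type.}
Choose an integrable form $t$ on $W'$ with $-\dv t\geq\Delta_{W'}+H'$, where $H'$ is effective and ample. Choose any integrable form $s$ on $W$. Set $H=p^*H'$ and
\[
s_k=\Av_k\big(s\cdot(u^{k*}t/t)^\theta\big)=\Av_k(s)\cdot\big(t/\Av_k(t)\big)^\theta.
\]
By definition $B_k^W\geq p^*B_k^{W'}$, so \eqref{goal} follows from \eqref{average}.

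It remains to choose $\theta$. Let $v$ be a divisorial valuation of $\C(W)$, and let $v'$ be its restriction to $\C(W')$; a trivial valuation has log discrepancy zero. Fix smooth projective models $\hat W\to\hat W'$, and let $\mathfrak j$ be the ideal of maximal minors of the differential. The usual log discrepancies satisfy $\ld_{\hat W'}(v')\leq\ld_{\hat W}(v)+v(\mathfrak j)$. Since $s$ is integrable, $\ld_{\hat W}(v)$ and the order along $v$ of any fixed ideal are bounded by a constant multiple of $\ld_s(v)$. Hence $\ld_t(v')\leq c\,\ld_s(v)$, with $c$ independent of $v$. For $c\theta<1$ we get
\[
\ld_s(v)+\theta\ld_{u^{k*}t}(v')-\theta\ld_t(v')>0.
\]
So $s\cdot(u^{k*}t/t)^\theta$ is integrable for all $k$, and so is $s_k$.

{\em Conclusion.}
Write $-\dv s_k=\Delta_W+\theta H+\Gamma_k-G_k$, where $\Gamma_k,G_k\geq0$ and the class of $G_k$ tends to zero. In both cases we can fix a small rational $\delta>0$ such that
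\[
A=(1-\delta)\theta H-\delta(K_W+\Delta_W)
\]
is ample. On a fixed log resolution of $(W,\Delta_W)$, the multiplicities of the pull-back of $G_k$ tend to zero uniformly. So $(W,\Delta_W+\frac{1-\delta}{\delta}G_k)$ is klt for large $k$. Its convex combination with the sub-klt pair $(W,\Delta_W+\Gamma_k-G_k)$ shows that $(W,\Delta_W+(1-\delta)\Gamma_k)$ is klt. Finally
\[
-(K_W+\Delta_W+(1-\delta)\Gamma_k)\equiv A-(1-\delta)G_k
\]
is ample for large $k$.
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{sectrivial}

We return to $\pi:X\to Y$ as in Subsection \ref{subreduction}. By Proposition \ref{propfibre} the very general fibre is of Fano type, and
\begin{equation}\label{contract}
(f^*)^{-k}\to0\quad\text{on }\Lambda_\R.
\end{equation}
It remains to prove that $\pi$ is locally trivial. Indeed, the fibres can then be identified compatibly with $\Lambda$, and assertions (2) and (3) follow. We will lift vector fields by means of a trace map, in the spirit of the vanishing theorem of Kawakami and Totaro \cite{KT25}.

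Fix $y\in Y$ and a small ball $U$ around $y$, which we shrink when necessary. On $X_0=\pi^{-1}(U)$ the higher cohomology of the structure sheaf vanishes, so $\Pic X_0=\Lambda$. For each $k$ choose a component of $g^{-k}(U)$, identify it with $U$, and let $X_k$ be its preimage in $X$. Then $f^k$ gives a finite map $u_k:X_k\to X_0$ over $U$, of some degree $e_k$.

\smallskip
{\em Step 1. There is a klt pair $(X_0,\Delta)$ such that $-(K_{X_0}+\Delta)$ is ample on $X_y$.}
Let $A_0$ be a relatively ample line bundle. On a very general fibre there is a klt boundary which is $\Q$-linearly equivalent to $-K-\eps A_0$, for some $\eps>0$. Sections extend from a very general fibre. So this boundary is the restriction of an effective $\Delta_0\sim_\Q-K_{X_0}-\eps A_0$.

By the restriction theorem, the multiplier ideal $\sJ(\Delta_0)$ is trivial along that fibre. Hence it contains $\pi^*h$ for some non-zero holomorphic function $h$ on $U$. With $D=\pi^*\dv h$, this says that $(X_0,\Delta_0-D)$ is sub-klt.

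Choose a rational $c>0$ such that $(U,c\dv h)$ is klt, and set $B_k=u_{k*}R_k/e_k$. Since $\pi$ is smooth, Lemma \ref{lemklt} shows that $(X_0,B_k+cD)$ is klt. The class of $K_{X_0}+B_k$ is $(f^*)^{-k}K$, which tends to zero. Taking the convex combination with weight $\theta=c/(1+c)$, we see that
\[
\Delta=\theta\Delta_0+(1-\theta)B_k
\]
is klt. The divisor $A=-(K_{X_0}+\Delta)\equiv\theta\eps A_0-(1-\theta)(K_{X_0}+B_k)$ is ample on $X_y$ for large $k$. We fix such a $\Delta$.

\smallskip
{\em Step 2. Vector fields on $U$ lift to $X_0$.}
Fix a hermitian metric on $T_{X/Y}$, and a constant $M$ such that its curvature is at least $-M\omega$ in the sense of Nakano. By \eqref{contract}, the class $A-(M+1)\omega_k$ is ample on $X_y$ for large $k$. Thus $u_k^*A-(M+1)\omega$ is ample on the fibre of $X_k$ over $y$. After shrinking $U$, this class contains a K\"ahler form on $X_k$. As $H^1(X_k,\sO)=0$, the line bundle $u_k^*(-K_{X_0})$ carries a singular metric with curvature at least $(M+1)\omega$ and multiplier ideal $\sJ(u_k^*\Delta)$. Set
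\[
\sN=\sO_{X_k}(R_k)\otimes\sJ(u_k^*\Delta),\qquad\text{where }R_k\sim K_{X_k}-u_k^*K_{X_0}.
\]
The manifold $X_k$ is K\"ahler and weakly pseudoconvex. The Nadel--Nakano vanishing theorem, which follows from the $L^2$ estimates of \cite{Dem82}, gives
\[
H^1(X_k,T_{X_k/U}\otimes\sN)=0.
\]
Since $(X_0,\Delta)$ is klt, a change of variables shows that the Jacobian of $u_k$ is a section of $\sN$.

Let $\xi$ be a holomorphic vector field on $U$. Tensor the relative tangent sequence of $X_k\to U$ by $\sN$. The vanishing shows that $\xi$ lifts to a meromorphic vector field on $X_k$ with poles bounded by $R_k$. We apply $du_k$ and then the trace $u_{k*}\sO_{X_k}(R_k)\to\sO_{X_0}$. The result is a holomorphic vector field on $X_0$ which lifts $e_k\xi$.

\smallskip
The flows of lifts of the coordinate vector fields trivialise $\pi$ near $y$. \qed

\section{Toric fibres}\label{sectoric}

\subsection{Proof of Theorem \ref{thmB}}

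The idea of mapping $Y$ to an affine quotient of the space of endomorphisms of the fibre is due to Amerik \cite{Ame03,AK17}. The automorphism group of $F$ need not be reductive. We deal with its unipotent radical by introducing a grading, as in \cite{BDHK18}.

Let $\C[x_1,\dots,x_m]$ be the Cox ring of $F$, and let $\alpha_i\in\Lambda$ be the degree of $x_i$. Set $\Theta=\operatorname{Hom}(\Lambda,\C^*)$. As $F$ is smooth and complete, each $\alpha_i$ belongs to a basis of $\Lambda$. So distinct degrees are not proportional. Write $\C^m=\bigoplus_\alpha E_\alpha$, where $E_\alpha$ is the coordinate subspace of the variables of degree $\alpha$.

By \cite[\S4]{Cox95}, the group of graded automorphisms of the Cox ring is $\tilde G=U\rtimes\tilde H$. Here $\tilde H=\prod_\alpha GL(E_\alpha)$, and the unipotent group $U$ adds to each variable a combination of non-linear monomials of the same degree. The automorphisms of $F$ acting trivially on $\Lambda$ form the group $G=\tilde G/\Theta$. We set $H=\tilde H/\Theta$. After the cover of Subsection \ref{subreduction}, $\pi$ has structure group $G$.

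An endomorphism of $F$ which acts on $\Lambda$ as $f^*$ lifts to a polynomial map $Q=(Q_1,\dots,Q_m)$ of $\C^m$ with $\deg Q_i=f^*\alpha_i$. The lift is unique up to $\Theta$. It is finite, since sections of the bundles $f^*L$ satisfy their characteristic polynomials and $f^*\Lambda$ has finite index. In particular $Q$ does not vanish on $E_\alpha$, so some $f^*\alpha_i$ is a multiple of $\alpha$. Thus $f^*$ permutes the rays spanned by the $\alpha_i$. After iteration
\[
f^*\alpha_i=q_i\alpha_i\qquad\text{with integers }q_i\geq2.
\]
Then $Q$ restricts to a finite homogeneous self-map $Q^\alpha$ of each $E_\alpha$.

Let $\tilde M$ be the set of all polynomial maps $Q$ with $\deg Q_i=q_i\alpha_i$ such that all the $Q^\alpha$ are finite. Then $\tilde M=\tilde M_0\times\mathcal W$, where $\tilde M_0$ is the set of product maps $(Q^\alpha)_\alpha$. It is affine, being defined by the non-vanishing of resultants. The vector space $\mathcal W$ consists of the tuples in which every monomial of $Q_i$ involves a variable whose degree is not $\alpha_i$. The group $\tilde G^2$ acts on $\tilde M$ by changes of coordinates on the source and the target. The projection to $\tilde M_0$ is equivariant, with $U^2$ acting trivially on $\tilde M_0$.

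The target copy of $\Theta$ acts freely. Let $M$ and $M_0$ be the quotients; they carry actions of $G^2$ and $H^2$. Let $\sP\to Y$ be the principal $G^2$-bundle of frames of $X$ and $g^*X$. The map $X\to g^*X$ induced by $f$ defines an equivariant holomorphic map $\sP\to M$.

\smallskip
{\em Step 1. Reduction to $H^2$.}
Fix a Euclidean norm on $\Lambda_\R$, and give $x_i$ the weight $w_i=\|\alpha_i\|$. By the triangle inequality, a monomial of degree $q_i\alpha_i$ which involves a variable whose degree is not $\alpha_i$ has weight greater than $q_iw_i$. These are finitely many strict inequalities. So we may replace the $w_i$ by integers, still depending only on $\alpha_i$. The formula $Q_i\mapsto t^{-q_iw_i}Q_i(t^{w_1}x_1,\dots,t^{w_m}x_m)$ is then the action of a central one-parameter subgroup of $\tilde H^2$. It is trivial on $\tilde M_0$ and has positive weights on $\mathcal W$.

We claim that for $Q\in\tilde M_0$ the differential $\operatorname{Lie}U^2\to\mathcal W$ of the orbit map is injective. It sends a pair of derivations $(\xi,\xi')$ to the tuple
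\[
\sum_{\alpha_j=\alpha_i}\frac{\partial Q_i}{\partial x_j}\,\xi(x_j)-\xi'(x_i)\circ Q.
\]
Consider the degree in the variables $x_j$ with $\alpha_j=\alpha_i$. The first term has degree $q_i-1\geq1$, and the second has degree zero. If the tuple vanishes, both terms vanish. The maps $Q^\alpha$ are dominant, so $\xi=\xi'=0$.

We thus have an $\tilde H^2$-invariant vector subbundle of $\tilde M\to\tilde M_0$ with fibre $\operatorname{Lie}U^2$. The base is affine and the group is reductive, so there is an invariant complement $C$. Consider the action map $U^2\times C\to\tilde M$. Over each point of $\tilde M_0$ it is equivariant for the one-parameter subgroup, which contracts both sides to a point, and it is \'etale at this point. So it is an isomorphism. Hence $\tilde M\simeq\tilde G^2\times^{\tilde H^2}C$, and we obtain an equivariant map $M\to G^2\times^{H^2}M_0$. The preimage of $M_0$ in $\sP$ is a principal $H^2$-bundle $\sP'$ with an equivariant map to $M_0$.

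\smallskip
{\em Step 2. Reduction to a stabiliser.}
The induced map from $Y$ to the affine variety $M_0/\!/H^2$ is constant. By Luna's theorem \cite[III.1]{Lun73}, each fibre of $M_0\to M_0/\!/H^2$ retracts equivariantly onto its unique closed orbit. So $\sP'$ reduces to the stabiliser of a point $[Q]$ of a closed orbit, which is a reductive group. After a finite \'etale cover of $Y$, it reduces to the identity component. This component is the image of $\prod_\alpha\Gamma_\alpha$, where $\Gamma_\alpha\subset GL(E_\alpha)^2$ is the identity component of the stabiliser of $Q^\alpha$. The groups $\Gamma_\alpha$ are reductive.

\smallskip
{\em Step 3. The groups $\Gamma_\alpha$ are tori.}
Let $q\geq2$ be the degree of $Q^\alpha$. Let a torus in $\Gamma_\alpha$ act with characters $\chi_i$ on the source coordinates and $\chi_i'$ on the target coordinates. The components of $Q^\alpha$ form a regular sequence, and the quotient algebra has graded character
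\[
\prod_i(1-t^q\chi_i')\Big/\prod_i(1-t\chi_i).
\]
This is a polynomial in $t$. Comparing the orders of vanishing at $t=\chi_i^{-1}$, we find that $\chi_i'=\chi_i^q$ after renumbering.

Consider a homomorphism $SL_2\to\Gamma_\alpha$. Let $\mu_j$ and $\mu_j'$ be the multiplicities of the weight $j$ in the source and in the target. Then $\mu'_{qj}=\mu_j$, and all other $\mu'_j$ vanish. The fixed subspaces of a one-dimensional unipotent subgroup have dimensions $\mu_0+\mu_1$ and $\mu_0'+\mu_1'=\mu_0$. The finite map $Q^\alpha$ sends the first into the second, so $\mu_1=0$. Hence $\mu_1'=\mu_2'=0$. So the target representation is trivial, and then so is the source. A connected reductive group which receives no non-trivial homomorphism from $SL_2$ is a torus.

\smallskip
{\em Step 4. Conclusion.}
The map $(x_i)\mapsto(x_i^{q_i})$ induces an endomorphism of $F$ and an endomorphism $[q]$ of $T=(\C^*)^m/\Theta$. By Step 3, the structure group of $\sP$ is conjugate to a subgroup of the graph of $[q]$. So there is a principal $T$-bundle $P$ such that
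\[
X\simeq P\times^TF,\qquad g^*X\simeq([q]_*P)\times^TF
\]
as $G$-bundles. In particular $g^*P$ and $[q]_*P$ induce the same $H$-bundle.

Since $\Theta$ is a direct factor of $(\C^*)^m$, both bundles lift to $m$-tuples of line bundles. After twisting one lift by a $\Theta$-bundle, they induce the same $\tilde H$-bundle. By the Krull--Schmidt theorem \cite{Ati56}, the two tuples differ by a permutation of variables of equal degree. Such a permutation commutes with $[q]$. After iteration we therefore have $g^*P\simeq[q]_*P$.

The variables belonging to a maximal cone of the fan identify $T$ with $(\C^*)^r$, in such a way that $[q]$ is diagonal. This gives \eqref{split}.

If $g$ is an automorphism, then $q_i$ is not an eigenvalue of $g^*$ on $H^2(Y,\Q)$ or on $H^1(Y,\Q)$. So a power of $L_i$ lies in $\Pic^0(Y)$, and there it lies in the finite kernel of $g^*-q_i$. Thus $L_i$ is a torsion line bundle, and it becomes trivial on a finite \'etale cover. \qed

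\subsection{Proof of Corollary \ref{corC}}

Both hypotheses pass to finite \'etale covers. By Theorem \ref{thmB} and the remark following it, it suffices to show that $F$ is toric whenever $f$ is ramified. We work on the cover of Subsection \ref{subreduction}.

\smallskip
{\em 1st case. $\dim X\leq4$.}
Since $X$ is not projective, $h^{2,0}(Y)=h^{2,0}(X)\neq0$. Hence $\dim F\leq2$. A rational surface with an endomorphism of degree at least two is toric \cite{Nak02}, and so is $\PP^1$.

\smallskip
{\em 2nd case. $a(X)=0$.}
Then $X$ contains only finitely many prime divisors \cite{FF79}. Their union $D$ contains the support of $R$ and satisfies $f^{-1}(D)=D$.

Let $G$ be the linear algebraic group of automorphisms of $F$ acting trivially on $\Lambda$. After a further \'etale cover, the structure group reduces to its identity component $G^0$. For general $y$, the divisor $D\cap X_y$ defines a $G^0$-orbit in a fixed linear system on $F$. Let $\Pi$ be the Zariski closure of the union of these orbits; it is irreducible. An invariant rational function on $\Pi$ defines a meromorphic function on $Y$, so it is constant. By Rosenlicht's theorem, $\Pi$ contains a dense orbit.

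Thus the pairs $(X_y,D\cap X_y)$ are isomorphic for general $y$, compatibly with $\Lambda$. So $F$ has an int-amplified endomorphism $u$ and a reduced divisor $D_F$ such that $u^{-1}(D_F)=D_F$ and $u$ is \'etale outside $D_F$. By a theorem of Meng and Zhong \cite{MZo23}, a rationally connected projective manifold with this property is toric. \qed

\end{document}
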